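# Rainbow Turán numbers of long paths and of trees with sublinear degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly edge-coloured graph of average degree at least $(1+o(1))k$ contains a rainbow copy of every tree with $k$ edges and maximum degree $o(k)$. In particular, the rainbow Turán number of the $k$-edge path is $(\frac12+o(1))kn$. This solves a problem of Keevash, Mubayi, Sudakov and Verstraëte asymptotically in $k$. The previous best constant was $\frac97$. The theorem extends to linear hypergraphs of every fixed uniformity and to oriented trees in regular digraphs.

## 1. Introduction

An edge-colouring is *proper* if intersecting edges have different colours. A subgraph is *rainbow* if all its edges have different colours. Let $\mathrm{ex}^*(n,T)$ be the largest number of edges in a properly coloured $n$-vertex graph with no rainbow copy of $T$, and let $P_k$ be the path with $k$ edges. Keevash, Mubayi, Sudakov and Verstraëte [12] asked in 2007 for the asymptotics of $\mathrm{ex}^*(n,P_k)$.

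### Previous results

The best general bounds known to us are, for $k\ge3$,
$$\tfrac k2\,n-O_k(1)\ \le\ \mathrm{ex}^*(n,P_k)\ \le\ \big(\tfrac97k+O(1)\big)n .$$
The lower bound is due to Johnston and Rombach [10]. The upper bound is due to Ergemlidze, Győri and Methuku [4], who improved the constant $\frac32$ of Johnston, Palmer and Sarkar [9]. The lower bound is sharp for $k=3,4,5$ [9, 7].

More is known for special host graphs.

- Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [3] found rainbow paths of length $(1-o(1))d$ in $d$-regular graphs. C. Wilson [16] extended this to $d$-regular digraphs.
- In $K_n$, Montgomery, Pokrovskiy and Sudakov [14] found rainbow copies of all trees on $(1-o(1))n$ vertices. Bowtell, Montgomery, Müyesser and Pokrovskiy [2] found a rainbow path on $n-1$ vertices for large $n$.

The Turán problem cannot be reduced to the regular case by passing to a subgraph. For $N\gg a$, the graph $K_{a,N}$ has average degree almost $2a$, but no subgraph of minimum degree above $a$.

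### New results

An $r$-uniform hypergraph, or $r$-graph, is *linear* if any two edges share at most one vertex. An *$r$-tree* is built from one vertex by repeatedly adding an $r$-edge that contains exactly one old vertex. For $r=2$ these are ordinary graphs and trees.

**Theorem 1.** For all $r\ge2$ and $\varepsilon>0$ there is $c>0$ with the following property. Every properly edge-coloured linear $r$-graph of average degree at least $(1+\varepsilon)k$ contains a rainbow copy of every $r$-tree with $k$ edges and maximum degree at most $ck$.

Write $\mathrm{ex}_L(n,T)$ for the largest number of edges in a $T$-free linear $r$-graph on $n$ vertices.

**Corollary 2.** Fix $r$, let $k\to\infty$ and $n/k\to\infty$, and let $T$ have $k$ edges and maximum degree $o(k)$.

1. If $T$ is a tree, for example $P_k$, then $\mathrm{ex}^*(n,T)=(\frac12+o(1))kn$.
2. If $T$ is an $r$-tree, then $\mathrm{ex}_L(n,T)=(\frac1r+o(1))kn$.

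The upper bounds follow from Theorem 1; for part 2, give every edge its own colour. For the lower bounds, take disjoint Steiner systems $S(2,r,N)$ with $(r-1)k-O(1)\le N\le(r-1)k$. These exist by [17], are cliques when $r=2$, and have too few vertices to contain $T$.

For $r=3$, part 2 improves the bounds $1.5kn$ for paths and $(2k-3)n$ for trees of Gyárfás, Ruszinkó and Sárközy [5]. For paths with general $r$ it improves the bound $(2r-3)kn/2$ of Zhou and Yuan (see [1]). It also confirms the leading term of the bound $(k/3+O(1))n$ conjectured for 3-uniform paths by Győri and Salia [6]. When the host is a Steiner triple system, the embedding statement was known for all 3-trees, by Im, Kim, Lee and Methuku [8].

Our digraphs have no loops or parallel arcs, but may have 2-cycles. A colouring is proper if arcs with a common tail, or with a common head, have different colours. The next theorem extends [16] from directed paths to oriented trees.

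**Theorem 3.** For every $\varepsilon>0$ there is $c>0$ with the following property. Every properly coloured digraph with all in- and out-degrees equal to $d\ge(1+\varepsilon)k$ contains a rainbow copy of every oriented tree with $k$ edges and maximum degree at most $ck$.

Section 2 also proves $\mathrm{ex}^*(n,P_k)\le(k-1)n$ for every $k$. Section 7 shows that the degree restriction in Theorem 1 cannot be removed when $r=4$. We do not decide whether it can be removed when $r=2$, or whether the coefficient of $n$ in $\mathrm{ex}^*(n,P_k)$ is exactly $k/2$.

### Method and credit

Our gluing step resembles an idea of Tang, Wu and Zhang [15], who determined the sharp linear Turán bound for the 3-uniform path with five edges. They call a vertex a *centre* of a subgraph if no long path starts there. A connection between two disjoint subgraphs glues rooted paths together, so it has to end at centres. They then use linearity to bound the number of such connections in a minimal counterexample.

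In their language, we measure the probability that a vertex is a centre of a *random* substructure, and we glue along a *random* connection.

Lemma 8 is the block-swapping argument from the proof of the Erdős–Sós conjecture by GPT-6 Astra (see [18]). Our induction on rooted trees is also modelled on that proof. The new difficulty is that each added edge consumes several things at once, for instance a vertex and a colour. Lemmas 7 and 9 handle this without losing a constant factor.

## 2. Tools and a first bound

Let $\Omega$ be a finite set, and let $D_p\subseteq\Omega$ contain each element independently with probability $p$. An *event* is an increasing function $f:2^\Omega\to\{0,1\}$. Put
$$\mu_p(f)=\mathbb E f(D_p),\qquad \partial_xf(D)=f(D\cup\{x\})-f(D\setminus\{x\}).$$
We use three standard results.

**Margulis–Russo formula.** $\frac{d}{dp}\mu_p(f)=\sum_x\mathbb E\,\partial_xf(D_p)$.

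**McDiarmid's inequality [13].** Suppose that changing whether $y\in D$ changes $Z(D)$ by at most $c_y$. Then
$$\Pr\big(|Z(D_p)-\mathbb EZ(D_p)|\ge t\big)\le2\exp\Big(-2t^2\Big/\sum_y c_y^2\Big).$$

**Kahn's theorem [11, Theorem 1.2].** For all $s$ and $\eta>0$ there is $\sigma>0$ such that the following holds. Give non-negative weights to the edges of a hypergraph whose edges have size at most $s$. Suppose the weight through each vertex is at most $1$, and the weight through each pair of vertices is less than $\sigma$. Then there is a matching of size at least $1-\eta$ times the total weight.

The next proposition is not needed later, but it shows the gluing argument in its simplest form.

**Proposition 4.** $\mathrm{ex}^*(n,P_k)\le(k-1)n$ for all $k\ge1$.

*Proof.* Let $G$ be properly coloured with no rainbow $P_k$. Let $\Omega$ be its set of vertices and colours. For an edge $e$, let $\hat e$ consist of its two ends and its colour. Put $f_{j,v}(D)=1$ if some rainbow $P_j$ starts at $v$ and has its colours and its other vertices in $D$. For $e=uv$, gluing gives
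$$f_{j+1,v}(D\cup\hat e)\ge f_{j,u}(D\setminus\hat e).$$
Summing over all pairs $(v,e)$ with $v\in e$, define
$$X_j=\sum\mathbb Ef_{j,v}(D_p\cup\hat e),\qquad Y_j=\sum\mathbb Ef_{j,v}(D_p\setminus\hat e).$$
Then $X_{j+1}\ge Y_j$, $X_1=2e(G)$ and $X_k=0$. Hence $2e(G)\le\sum_{j=1}^{k-1}(X_j-Y_j)$.

The event $f_{j,v}$ does not depend on whether $v\in D$. For fixed $v$, the pairs $\hat e\setminus\{v\}$ are disjoint. A non-constant event $g$ on two elements $x,y$ has $\mathbb E\partial_xg+\mathbb E\partial_yg\in\{1,2p,2(1-p)\}$. Conditioning on the elements outside each pair and using the Margulis–Russo formula, we get
$$2\min(p,1-p)\,(X_j-Y_j)\le\sum_v\frac d{dp}\mu_p(f_{j,v}).$$
Sum over $j$ and integrate over $p\in[0,1]$ to obtain $e(G)\le(k-1)n$. ∎

## 3. A common generalisation

A *host* is a finite non-empty set of *arcs*. An arc is an ordered $r$-tuple of distinct vertices, and each arc has a colour. Let $V$ be the set of vertices that occur. Let $\Omega$ be the disjoint union of $V$ and the set of colours; its members are *elements*. For an arc $a$, let $\hat a\subseteq\Omega$ consist of its $r$ vertices and its colour.

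An *ordered $r$-tree* is an $r$-tree whose edges are ordered tuples. An *embedding* of it is an injection into $V$ that sends its edges to arcs of distinct colours.

**Theorem 5.** For all $r\ge2$, $K\ge1$ and $0<\varepsilon\le1$ there is $c>0$ such that the following holds. Let $a=(a_1,\dots,a_r)$ be a uniformly random arc of a host, and let $w:V\to[0,K/k]$. Assume:

- **(H1)** All the $a_i$ have the same law $\pi$.
- **(H2)** $\Pr(x\in\hat a\mid a_i=v)\le w(v)$ for all $i$, $v$ and $x\in\Omega\setminus\{v\}$.
- **(H3)** For distinct $x,y\in\Omega$, the arcs that contain both together cover at most $K$ vertices.
- **(H4)** $\bar w:=\sum_v\pi(v)w(v)\le\frac1{(1+\varepsilon)k}$.

Then every ordered $r$-tree with $k$ edges and maximum degree at most $ck$ has an embedding.

*Deduction of Theorem 1.* Take a subhypergraph with the fewest vertices among those of average degree at least $(1+\varepsilon)k$. Its minimum degree is at least $k/r$, since otherwise we could delete a vertex. Let the arcs be all orderings of its edges, and order the edges of the tree arbitrarily.

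Then (H1) holds with $\pi(v)$ proportional to $d(v)$. Put $w(v)=1/d(v)$ and $K=r$. Two elements lie in at most one edge, which gives (H2) and (H3). Finally, $\bar w$ is the reciprocal of the average degree, which gives (H4). ∎

*Deduction of Theorem 3.* Take $r=2$, $K=3$ and $w\equiv1/d$. ∎

### Conventions

Suppose Theorem 5 fails for some $r,K,\varepsilon$. Then there is a sequence of counterexamples with $k\to\infty$ in which the tree has maximum degree $\Delta=o(k)$. We work along this sequence, and "tree" means ordered $r$-tree. All error terms depend only on $k$, $\Delta$ and fixed constants. In particular, they do not depend on $|\Omega|$.

Define $L$, $\delta$ and $q$ by
$$L=1+\varepsilon/2=e^{16rK\delta},\qquad q=1+16rK/k .$$
Thus $q^m\le L\le2$ whenever $m\le\delta k$.

An *exploration from $z$* in a tree is a sequence of edges $e_1,\dots,e_s$ in which each $e_i$ meets $\{z\}\cup e_1\cup\dots\cup e_{i-1}$ in exactly one vertex $t_i$. It is a *path* if $t_{i+1}\in e_i\setminus\{t_i\}$ for all $i<s$.

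Given an embedding $\phi$, the *new elements* at step $i$ form the $r$-set
$$N_i=\widehat{\phi(e_i)}\setminus\{\phi(t_i)\}.$$
These sets are pairwise disjoint. The *cost* of the exploration is $L\sum_iw(\phi(t_i))$.

A random embedding $\phi$ is *$\lambda$-spread* along the exploration if, for all $i$ and $x$,
$$\Pr\big(x\in N_i\mid\phi(z),\phi(e_1),\dots,\phi(e_{i-1})\big)\le\lambda\,w(\phi(t_i)).$$
By averaging, this bound survives if we condition on less information, provided that the information still determines $\phi(t_i)$.

Suppose $\lambda\le2$ and $x\ne y$. Conditionally on $\phi(z)$, we have
$$\Pr(x\in N_i,\ y\in N_j)\le K(2K/k)^2\quad\text{unless $i=j$ and $t_i=z$.}\tag{1}$$
For $i\ne j$, apply the spread bound twice. Now let $i=j$ and $t_i\ne z$. By (H3), $\phi(t_i)$ must be one of at most $K$ vertices determined by $x$ and $y$. It is a new element of an earlier step, so again we can apply the spread bound twice.

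## 4. Random embeddings that are spread from both ends

**Lemma 6.** Let $X=(X_1,\dots,X_m)$ and $Y=(Y_1,\dots,Y_n)$ be finitely supported random sequences with $m,n\le\delta k$. Suppose each term determines an $r$-subset of $\Omega$. Suppose also that, given the earlier terms of its own sequence, this subset contains any fixed element with probability at most $2K/k$.

Then $X$ and $Y$ have a coupling in which every set of $X$ is disjoint from every set of $Y$, and for all $i,j$,
$$\Pr(X_i=x\mid X_{<i},Y_{\le j})\le q^j\Pr(X_i=x\mid X_{<i}),$$
$$\Pr(Y_j=y\mid X_{\le i},Y_{<j})\le q^i\Pr(Y_j=y\mid Y_{<j}).$$

*Proof.* We construct the law $\nu_{i,j}$ of $(X_{\le i},Y_{\le j})$ by induction on $i+j$, so that it has marginals $\nu_{i-1,j}$ and $\nu_{i,j-1}$. For $i=0$ or $j=0$ the law is given.

Condition on $(X_{<i},Y_{<j})$. Let $P$ be the conditional law of $X_i$ under $\nu_{i,j-1}$, and let $Q$ be that of $Y_j$ under $\nu_{i-1,j}$. Call $(x,y)$ a *conflict* if the corresponding sets meet. By induction, $P$ and $Q$ are at most twice the original conditional laws. So any fixed value on one side conflicts with mass at most $\gamma=4rK/k\le1/6$ on the other side.

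Start with $P\otimes Q$. For a conflict $(x,y)$, let $G_{xy}$ be the set of pairs $(x',y')$ such that none of $(x',y')$, $(x,y')$, $(x',y)$ is a conflict. This set has measure at least $1-3\gamma\ge\frac12$. For every conflict $(x,y)$ and every $(x',y')\in G_{xy}$, take the amount
$$\frac{P(x)Q(y)P(x')Q(y')}{(P\otimes Q)(G_{xy})}.$$
Subtract it from $(x,y)$ and $(x',y')$, and add it to $(x,y')$ and $(x',y)$.

These changes preserve both marginals and leave mass zero on every conflict. Any other pair loses at most a $2\gamma$ fraction of its mass and gains at most a $4\gamma$ fraction. So we obtain a conflict-free coupling of $P$ and $Q$ that is at most $(1+4\gamma)\,P\otimes Q=q\,P\otimes Q$.

Use this coupling to define $\nu_{i,j}$. Revealing either of $X_i,Y_j$ multiplies the conditional probabilities of the other by at most $q$, as required. ∎

**Lemma 7.** Let $F$ be a tree with $m\le\delta k$ edges, and let $o,z$ be vertices of $F$. Let $e_1,\dots,e_m$ be an exploration from $o$ whose first $\ell\ge0$ edges form the path from $o$ to $z$. There is a random embedding $\phi$ of $F$ such that:

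- **(a)** the image of every vertex has law $\pi$;
- **(b)** $\phi$ is $q^m$-spread along $e_1,\dots,e_m$ from $o$;
- **(c)** $\phi$ is $q^m$-spread along $e_\ell,\dots,e_1$ from $z$.

*Proof.* Root $F$ at $o$ and use induction on $m$. For $m=0$, sample $\phi(o)$ from $\pi$. Subtrees inherit the order of the edges. In a subtree that does not contain $z$, its own root plays the role of $z$. We view an embedding with a given root image as a sequence of arcs, each determining its set of new elements.

*Case 1: $o$ lies in at least two edges.* Let $F_1$ consist of $e_1$ and all edges below it, and let $F_2$ be the rest. Both are rooted at $o$. Sample $v\sim\pi$. Condition the two inductive embeddings on having root image $v$, and couple them by Lemma 6.

Their union is an embedding of $F$. The law of each part is unchanged, so (a) and (c) hold. Lemma 6 gives (b) with constant $q^{e(F_1)}q^{e(F_2)}=q^m$.

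*Case 2: $o$ lies only in $e_1$.* Let $F_1,\dots,F_{r-1}$ be the subtrees rooted at the other vertices of $e_1$. Let $m_j=e(F_j)$, and let $\phi_j$ be the inductive embedding of $F_j$.

Fix $j$, and let $i$ be the position of the root of $F_j$ in $e_1$. Condition on the root image $u$ of $\phi_j$. Take a uniformly random arc $a$ with $a_i=u$, viewed as a one-term sequence with set $\hat a\setminus\{u\}$. Couple it with $\phi_j$ by Lemma 6. Since $u\sim\pi$, we obtain a law for $(a,\phi_j)$ with these properties:

- $a$ is a uniformly random arc, by (H1), and $\phi_j$ has its original law.
- $\phi_j$ uses no element of $\hat a$ except $u$.
- Given $a$, the embedding $\phi_j$ is $q^{m_j+1}$-spread.
- Given $\phi_j$, each $x\ne u$ lies in $\hat a$ with probability at most $q^{m_j}w(u)$.

Now sample one uniform arc $a$ as the image of $e_1$. Given $a$, couple the conditional laws of $\phi_1,\dots,\phi_{r-1}$ one after another by Lemma 6. At each stage, treat the embeddings already coupled as one sequence in the inherited order. Once $j$ of them are coupled, this sequence is $q^{1+m_1+\dots+m_j}$-spread.

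The result is an embedding of $F$ that satisfies (b); for $e_1$ itself, use (H2). The law of each pair $(a,\phi_j)$ is preserved, so (a) holds. Property (c) holds for $e_\ell,\dots,e_2$ by induction, and for $e_1$ by the last property in the list. ∎

## 5. Thresholds

For an event $f$ and a set $R\subseteq\Omega$, define
$$\theta(f)=\int_0^1(1-\mu_p(f))\,dp,\qquad f^{+R}(D)=f(D\cup R),\qquad f^{-R}(D)=f(D\setminus R).$$
Let $(f\square g)(D)=1$ if $D$ contains disjoint sets $A,B$ with $f(A)=g(B)=1$.

**Lemma 8.** $\theta(f\square g)\le\theta(f)+\theta(g)$.

*Proof.* A *marked ordering* is an ordering of $\Omega$ with a bar in one of the $|\Omega|+1$ possible positions. For uniform $p\in[0,1]$, the size of $D_p$ is uniform on $\{0,\dots,|\Omega|\}$. Hence $\theta(f)$ is the proportion of marked orderings whose part to the left of the bar fails $f$.

Suppose the left part satisfies $f$ but fails $f\square g$. Write the marked ordering as $AB|Z$, where $A$ is the shortest prefix satisfying $f$. Then $B$ fails $g$. The map $AB|Z\mapsto B|AZ$ is injective, because $A$ can be recovered as the shortest segment starting at the bar that satisfies $f$. So these marked orderings have proportion at most $\theta(g)$. ∎

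For $0<\rho<\frac12$, define the truncated threshold
$$\theta_\rho(f)=\rho+\int_\rho^{1-\rho}(1-\mu_p(f))\,dp.$$
Then $|\theta_\rho(f)-\theta(f)|\le\rho$. Integration by parts gives
$$\int_\rho^{1-\rho}p\,\frac d{dp}\mu_p(f)\,dp\le\theta_\rho(f)\le1.\tag{2}$$

In the next lemma it is essential that $C$ does not depend on $M$.

**Lemma 9.** Fix $\rho$ and $M$, put $C=2K\rho^{-r}+2$, and let $k$ be large. Consider an $L$-spread random embedding of a path with at most $M$ edges, whose starting vertex has a fixed image. Let $R$ be its set of new elements and $\alpha$ its cost. Then every event $f$ satisfies
$$\mathbb E\big[e^{-\alpha}\theta_\rho(f^{-R})\big]\le\theta_\rho(f)+C/k,\tag{3}$$
$$\mathbb E\big[e^{-\alpha}\big(1-\theta_\rho(f^{+R})\big)\big]\le1-\theta_\rho(f)+C/k.\tag{4}$$

*Proof.* List $R$ edge by edge as $x_1,\dots,x_s$, where $s\le rM$. Put $R_{<j}=\{x_1,\dots,x_{j-1}\}$. Let $p\in[\rho,1-\rho]$, and let $D=D_p$ be independent of $R$. Telescoping gives
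$$f(D)-f(D\setminus R)=\sum_j\mathbf 1[x_j\in D]\;\partial_{x_j}f(D\setminus R_{<j}).$$
For fixed $R$, the set $D\setminus R_{<j}$ has the law of $D$ conditioned to miss $R_{<j}$. Therefore
$$\mathbb E[f(D)-f(D\setminus R)]=p\sum_x\mathbb E_D\big[\partial_xf(D)\,Z_x(D)\big],\tag{5}$$
where
$$Z_x(D)=\sum_{j=1}^s(1-p)^{1-j}\,{\Pr}_R\big(x_j=x,\ R_{<j}\cap D=\emptyset\big).$$

The terms with $j\le r$ come from the first edge and total at most $2K\rho^{-r}/k$. Let $Z'_x$ be the sum of the other terms, and put $b_x=\Pr(x\in R\setminus N_1)$. Then
$$\mathbb EZ'_x=b_x\le\mathbb E\alpha=O(1/k),\qquad Z'_x\le\rho^{-s}b_x,\qquad\sum_xb_x\le s.$$

For $y\ne x$, let $b_{xy}$ be the probability that $x\in R\setminus N_1$ and $y\in R$. Changing whether $y\in D$ changes $Z'_x$ by at most $\rho^{-s}b_{xy}$. Changing whether $x\in D$ has no effect on it. By (1), $b_{xy}=O(k^{-2})$. Also $\sum_yb_{xy}\le sb_x=O(1/k)$. Hence $\sum_yb_{xy}^2=O(k^{-3})$, and McDiarmid's inequality gives
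$$\Pr(Z'_x>b_x+1/k)\le e^{-\Omega(k)}.$$

Summed over $x$, these exceptional outcomes contribute at most $s\rho^{-s}e^{-\Omega(k)}$ to (5) through the terms $Z'_x$. By the Margulis–Russo formula,
$$\mathbb E[f(D)-f(D\setminus R)]\le\Big(\mathbb E\alpha+\frac{C-1}k\Big)\,p\,\frac d{dp}\mu_p(f)+O(k^{-2}).$$
Integrating over $[\rho,1-\rho]$ and using (2), we obtain
$$\mathbb E\big[\theta_\rho(f^{-R})-\theta_\rho(f)\big]\le\theta_\rho(f)\,\mathbb E\alpha+\frac{C-1}k+O(k^{-2}).$$

The difference on the left is always non-negative, so multiplying it by $e^{-\alpha}$ preserves the bound. Since $\alpha\le2KM/k$, we also have $\mathbb Ee^{-\alpha}=1-\mathbb E\alpha+O(k^{-2})$. Adding $\theta_\rho(f)\,\mathbb Ee^{-\alpha}$ to both sides proves (3).

For (4), apply (3) to the event $f^*(D)=1-f(\Omega\setminus D)$. It satisfies $\theta_\rho(f^*)=1-\theta_\rho(f)$ and $(f^*)^{-R}=(f^{+R})^*$. ∎

The last lemma of this section handles the parts of a tree that lie close to its leaves.

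**Lemma 10.** Fix $s$. Let $S_1,\dots,S_n$, with $n\le k$, be random subsets of $\Omega$ of size at most $s$. Suppose that, uniformly over $i$ and distinct $x,y$,
$$\Pr(x\in S_i)=O(1/k),\qquad \ell_x:=\sum_i\Pr(x\in S_i)\le\beta,\qquad\ell_{xy}:=\sum_i\Pr(x,y\in S_i)=o(1).$$
Let $g(D)=1$ if $D$ contains pairwise disjoint sets $S'_1,\dots,S'_n$, where each $S'_i$ is a possible value of $S_i$. Then $\theta(g)\le\beta+o(1)$, uniformly in $\beta$.

*Proof.* Fix $\eta>0$. It suffices to show that if $\beta+2\eta\le1$, then $g(D_{\beta+2\eta})=1$ with probability $1-o(1)$. Put $p=\beta+\eta$. Split $D_{\beta+2\eta}$ randomly into disjoint sets $D$ and $D'$, distributed as $D_p$ and $D_\eta$.

Form a hypergraph on $[n]\sqcup\Omega$ in which the edge $\{i\}\cup S$ has weight
$$\Pr(S_i=S)\,p^{-|S|}\,\mathbf 1[S\subseteq D].$$

The weight through $i$ has mean $1$. Changing whether $y\in D$ changes it by at most $\eta^{-s}\Pr(y\in S_i)$, and the squares of these bounds sum to $O(1/k)$. By McDiarmid's inequality, with probability $1-o(1)$ the weight through every $i$ is $1\pm k^{-1/3}$. The same holds for the weights defined with $D',\eta$ in place of $D,p$.

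Let $U_x$ be the weight through an element $x$ when $D$ is replaced by $D\cup\{x\}$. Its mean is $\ell_x/p\le1-\eta$. Changing whether $y\in D$ changes it by at most $\eta^{-s}\ell_{xy}$, and
$$\sum_{y\ne x}\ell_{xy}^2\le s\,\ell_x\max_{y\ne x}\ell_{xy}=o(1).$$
So $\Pr(U_x>1)=o(1)$, uniformly in $x$. We always have $U_x\le\eta^{-s}\ell_x$, and $\sum_x\ell_x\le sk$. By Markov's inequality, with probability $1-o(1)$ the edges containing some $x$ with $U_x>1$ have total weight $o(k)$.

Delete these edges and divide the remaining weights by $1+k^{-1/3}$. Now every vertex has weight at most $1$, every pair has weight $o(1)$, and the total weight is $n-o(k)$. Kahn's theorem provides disjoint sets $S'_i\subseteq D$ for all but $o(k)$ indices.

Choose the remaining sets greedily inside $D'$. At every step only $o(k)$ elements of $D'$ have been used. They meet edges through the current index of total $D'$-weight $o(k)\cdot O(1/k)=o(1)$. So a choice is always available. ∎

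## 6. Gluing, and the proof of Theorem 5

For a rooted tree $T$ and $v\in V$, put $f_{T,v}(D)=1$ if some embedding of $T$ sends the root to $v$ and has its colours and its other vertices in $D$. This event does not depend on whether $v\in D$. Define
$$\Theta(T)=\sum_v\pi(v)\,\theta(f_{T,v}).$$
In the language of [15], this is the probability that a random vertex is a centre, with respect to $T$, of a random substructure. A one-vertex tree has $\Theta=0$. If $\Theta(T)<1$, then $T$ has an embedding.

**Lemma 11.** Let $T$ be a rooted tree of maximum degree at most $\Delta$.

1. If $T$ is obtained by identifying the roots of $T_1$ and $T_2$, then $\Theta(T)\le\Theta(T_1)+\Theta(T_2)$.
2. Suppose the root of $T$ lies in just one edge, and $T_1,\dots,T_{r-1}$ are the subtrees rooted at the other vertices of that edge. Then $\Theta(T)\le\sum_j\Theta(T_j)+o(1)$.
3. Let $F$ have root $o$ and $m\le\delta k$ edges. Suppose $T$ is obtained by identifying the root of $T'$ with a vertex $z$ of $F$, and is rooted at $o$. Then
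$$\Theta(T)\le\Theta(T')+Lm\bar w+o(1).$$

*Proof of 1.* We have $f_{T,v}\ge f_{T_1,v}\square f_{T_2,v}$. Apply Lemma 8 and average over $v$.

*Proof of 2.* Send the root edge to a uniformly random arc $a$, and put $R=\hat a$. Let $v$ and $u_j$ be the images of the roots of $T$ and $T_j$. Each has law $\pi$. Gluing gives
$$f_{T,v}^{+R}\ge f_{T_1,u_1}^{-R}\square\cdots\square f_{T_{r-1},u_{r-1}}^{-R}.$$
So $\theta(f_{T,v}^{+R})\le\sum_j\theta(f_{T_j,u_j}^{-R})$ by Lemma 8.

By (H2), the arc is $1$-spread from each of its vertices, with cost $O(1/k)$. For any fixed $\rho$, Lemma 9 gives
$$\mathbb E\theta(f_{T,v}^{+R})\ge\Theta(T)-2\rho-o(1),\qquad\mathbb E\theta(f_{T_j,u_j}^{-R})\le\Theta(T_j)+2\rho+o(1).$$
Since $\rho$ is arbitrary, part 2 follows.

*Proof of 3.* Fix $\rho$ and $M$, and let $C$ be as in Lemma 9.

**The core and the twigs.** The *branch* of an edge of $F$ consists of that edge and all edges of $F$ below it. The *core* is the subtree formed by the $o$–$z$ path and all edges whose branch has at least $M$ edges. The remaining edges split into maximal branches, which we call *twigs*. Each twig is rooted in the core, has fewer than $M$ edges, and has just one edge at its root.

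Consider the core edges that are off the $o$–$z$ path and have no core edge below them. Their branches are edge-disjoint, so there are at most $m/M$ of them. We can therefore explore the core from $o$ by taking the $o$–$z$ path and then at most $m/M$ further descending paths. Cut these paths into *blocks*, which are paths of at most $M$ edges. This can be done with at most $2k/M+1$ blocks. Explore the twigs last.

Let $\phi$ be the random embedding given by Lemma 7 for this exploration. Let $\psi$ be its restriction to the core, and let $R$ be the set of all vertices and colours used by $\psi$. Put
$$v=\phi(o),\qquad u=\phi(z),\qquad h=f_{T,v},\qquad f=f_{T',u}.$$
Let $\alpha$ be the cost of the core in this exploration. Let $\beta$ be the conditional expectation, given $\psi$, of the cost of the twigs. By Lemma 7(a),
$$\mathbb E\alpha+\mathbb E\beta=Lm\bar w.\tag{6}$$

**Revealing the core from $o$.** First reveal $v$, which determines $h$. Then reveal the blocks in order. Given the past, each block satisfies the hypotheses of Lemma 9. Apply (4) successively to $h^{+R'}$, where $R'$ is the set of new elements revealed so far. At the end $R'=R\setminus\{v\}$, and then $h^{+R'}=h^{+R}$. Since $v\sim\pi$, this gives
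$$\mathbb E\big[e^{-\alpha}\big(1-\theta_\rho(h^{+R})\big)\big]\le1-\Theta(T)+\rho+\frac{2C}M+o(1).\tag{7}$$

**Revealing the core from $z$.** Now reveal $u$ first, which determines $f$. Then reveal the $o$–$z$ path backwards, followed by the other blocks in their original order. By Lemma 7(c) and (b), $\phi$ is $L$-spread along this exploration too.

Its new elements form $R\setminus\{u\}$, and $f^{-(R\setminus\{u\})}=f^{-R}$. Its cost is $\alpha+L(w(u)-w(v))=\alpha+O(1/k)$. Applying (3) successively and using $u\sim\pi$, we get
$$\mathbb E\big[e^{-\alpha}\theta_\rho(f^{-R})\big]\le\Theta(T')+\rho+\frac{2C}M+o(1).\tag{8}$$

**Packing the twigs.** Condition on $\psi$, and let $S_i$ be the set of new elements of the $i$th twig. Each twig is $L$-spread from its root. Hence
$$\Pr(x\in S_i)\le2KM/k,\qquad\sum_i\Pr(x\in S_i)\le\beta.$$

Let $x\ne y$. By (H3) and the injectivity of $\psi$, there are at most $K\Delta$ twigs whose root edge can contain both $x$ and $y$. Each does so with probability at most $2K/k$. By (1), all other ways of having $x,y\in S_i$ have total probability $O(k^{-2})$ for each twig. Therefore
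$$\sum_i\Pr(x,y\in S_i)=O(\Delta/k)=o(1).$$
The event $g=g_\psi$ of Lemma 10 thus satisfies $\theta(g)\le\beta+o(1)$, uniformly in $\psi$.

**Gluing.** We claim that $h^{+R}\ge f^{-R}\square g$. Let $A,B$ be disjoint with $f^{-R}(A)=g(B)=1$. Then $T'$ has an embedding rooted at $u$ whose other elements lie in $A\setminus R$. The twigs have embeddings at their roots in $\psi$ whose sets of new elements are disjoint, lie in $B$, and avoid $R$. Together with $\psi$, these form an embedding of $T$ inside $A\cup B\cup R$, rooted at $v$. This proves the claim.

By Lemma 8, $\theta(h^{+R})\le\theta(f^{-R})+\beta+o(1)$. Consequently
$$1\le\big(1-\theta_\rho(h^{+R})\big)+\theta_\rho(f^{-R})+\beta+2\rho+o(1).$$
Multiply by $e^{-\alpha}$ and take expectations. Using $1-\alpha\le e^{-\alpha}\le1$ together with (6), (7) and (8), we obtain
$$\Theta(T)\le\Theta(T')+Lm\bar w+4\rho+\frac{4C}M+o(1).$$
Since $C$ does not depend on $M$, we can make $4\rho+4C/M$ arbitrarily small by choosing first $\rho$ and then $M$. ∎

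**Proof of Theorem 5.** Let $\xi=o(1)$ be a non-negative bound on the errors in Lemma 11, and put $b=\lfloor\delta k/4\rfloor$. We show by induction on $j\ge1$ that every rooted tree $S$ with $n\le jb$ edges and maximum degree at most $\Delta$ satisfies
$$\Theta(S)\le Ln\bar w+(r+2)^j\xi.\tag{9}$$

If $n\le4b$, apply Lemma 11(3) with $T'$ a single vertex.

Otherwise, let $z$ be a vertex farthest from the root such that the subtree $S_z$ below $z$ has more than $n-b$ edges. Fewer than $b$ edges lie outside $S_z$, so Lemma 11(3) bounds $\Theta(S)$ in terms of $\Theta(S_z)$. Consider the branches of the edges immediately below $z$.

- Suppose one branch has at least $b$ edges. Separate it from the rest of $S_z$ by part 1, and apply part 2 to it. The rest of $S_z$ has at most $n-b$ edges. So does each of the $r-1$ subtrees from part 2, by the choice of $z$.
- Suppose all branches have fewer than $b$ edges. Then some of them together have between $b$ and $2b$ edges. Part 1 splits $S_z$ into two trees with at most $n-b$ edges each.

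In both cases we reach at most $r$ edge-disjoint trees with at most $(j-1)b$ edges each, at an additional error of at most $2\xi$. Since $r(r+2)^{j-1}+2\le(r+2)^j$, this proves (9).

Apply (9) to the tree $T$ of our counterexample, with any root and with $j=\lceil k/b\rceil$. This value of $j$ is bounded. By (H4),
$$\Theta(T)\le\frac{1+\varepsilon/2}{1+\varepsilon}+o(1)<1.$$
So $T$ has an embedding, a contradiction. ∎

## 7. The degree restriction cannot be dropped

**Proposition 12.** There is $\varepsilon_0>0$ such that, for infinitely many $k$, some regular linear 4-graph of degree at least $(1+\varepsilon_0)k$ omits some 4-tree with $k$ edges.

*Proof.* Let $m$ be a large prime. Replace each point of the projective plane of order 3 by a *fibre* of $m$ vertices. Over each line, place the $m^2$ edges $(x,y,x+y,x+2y)$ with $x,y\in\mathbb Z_m$. Here each fibre is identified with $\mathbb Z_m$ by a uniformly random bijection, chosen independently for every point–line incidence. The result is linear and $4m$-regular.

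For a small $\eta>0$, let $T$ consist of one edge together with $\lceil(2-\eta)m\rceil$ pendant edges at each of two of its vertices. It has $k\le(4-2\eta)m+3$ edges. So it suffices to show that $T$ is absent with positive probability.

Suppose a copy has its two high-degree vertices at $u$ and $v$. Their fibres are distinct and determine a line $\Lambda$. At most $m$ pendant edges lie over $\Lambda$, because they use distinct vertices of a third fibre on $\Lambda$.

Let $a_1m,a_2m,a_3m$ be the numbers of pendant edges at $u$ over the other three lines through its point. Define $b_1m,b_2m,b_3m$ likewise for $v$. The two triples of lines meet in nine distinct points off $\Lambda$. In each of these nine fibres, the two corresponding families of edges must be disjoint. Hence
$$\sum a_i\ge1-\eta,\quad\sum b_j\ge1-\eta,\quad\sum a_i+\sum b_j\ge3-2\eta,\quad a_i+b_j\le1.\tag{10}$$

Fix $u$, $v$ and the six numbers, and reveal all bijections at the points of $\Lambda$. The expected number of ways to choose the six families disjointly is
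$$\prod_i\binom m{a_im}\prod_j\binom m{b_jm}\prod_{i,j}\frac{\binom{(1-a_i)m}{b_jm}}{\binom m{b_jm}}=\exp\big(m\,\Phi(a,b)+O(\log m)\big),$$
where $\Phi$ is continuous, by Stirling's formula.

When $\eta=0$, (10) forces $a_i=t$ and $b_j=1-t$ for all $i,j$ and some $t\in[\frac13,\frac23]$. At such a point $\Phi=6H(t)-9H(t)<0$, where $H(t)=-t\log t-(1-t)\log(1-t)$. By compactness, for small fixed $\eta>0$ the function $\Phi$ is negative and bounded away from zero on the set (10). A union bound over the $O(m^8)$ choices of $u$, $v$ and the six numbers finishes the proof. ∎
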